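# Airy lines and asymptotic solitons of the Kadomtsev–Petviashvili II equation for step-like initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the leading edge of a two-dimensional dispersive shock wave of the KP-II equation, for small dispersion or large time. The initial datum is bounded and vanishes to the right of a curve; no symmetry or spectral assumption is made. We show that a front which has outrun the linear waves is the zero set $x=F(y,t)$ of a least action problem for a single path. Ahead of it the solution is exponentially small. At every point where $F$ is differentiable, hence almost everywhere, the solution splits pointwise into an infinite train of line solitons of amplitude $\frac12(F_t-3F_y^2)$. For a compressive wedge this proves the Mach stem of an undular bore predicted by Biondini, Bivolcic and Hoefer, with up to eightfold amplification. For an expansive wedge it corrects their prediction: the leading solitons survive at every angle.

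## 1. Introduction and results

The subject of this paper is the Cauchy problem for the KP-II equation
$$(u_t+6uu_x+\varepsilon^2u_{xxx})_x+3u_{yy}=0,\tag{1}$$
$$u(x,y,0)=V(x,y),\qquad V=0\ \text{ for }\ x>C_0(1+|y|),\tag{2}$$
as $\varepsilon\to0$. The datum is bounded and need not decay in any other direction. When $V$ is constant in sectors, a rescaling turns this limit into the long-time limit for $\varepsilon=1$.

In one space dimension the picture is classical. Gurevich and Pitaevskii [12] described the oscillatory zone created by a step. Khruslov [14] proved that its front splits into infinitely many *asymptotic solitons*, and Khruslov and Kotlyarov [15] did so for the modified KdV equation. Claeys and Grava [6] found the same structure at small dispersion. Bertola and Minakov [3] connected the soliton train to the elliptic wave by means of Laguerre parametrices.

Much less is known in two dimensions. Special solutions that split into curved asymptotic solitons were constructed in [2, 17], but not from prescribed Cauchy data. Two-dimensional shocks have been studied numerically and by modulation theory; see [11] and, for a wedge-shaped step, Biondini, Bivolcic and Hoefer [4]. Recently Quastel and Rodriguez [18] represented the solution of (1) as an expectation over the Airy line ensemble. In [19] they deduced the *weak* limit of $u$ for smooth compactly supported data and for a parabolic step. As they point out, their theorem does not determine the waveform. We determine it at the leading edge.

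Let $\mathcal S=\operatorname{supp}V$. To a point $\omega=(x,y,t)$, $t>0$, we attach a parabola in the plane $(X,Y)$ of the datum,
$$P_\omega(Y)=x+\frac{(Y-y)^2}{12t}.\tag{3}$$
Let $\Omega$ be the open set of those $\omega$ for which $\mathcal S\subset\{X<P_\omega(Y)\}$. These are the points that linear waves have not yet reached. A *path* is a function $\gamma=P_\omega-h$ with $0\le h\in H^1\cap L^1(\mathbb R)$. We put
$$I(h)=\int\Big(\frac{h'^2}{4}+\frac{h}{12t}\Big)dY,\qquad J_\omega(\gamma)=\int V(\gamma(Y),Y)\,dY-I(h),\tag{4}$$
$$S(\omega)=\max\{J_\omega(\gamma):\ \text{the graph of }\gamma\text{ meets }\mathcal S\},\qquad\omega\in\Omega.\tag{5}$$
By Lemma 2.3, $S$ decreases strictly in $x$, and its zero set is the graph $x=F(y,t)$ of a locally Lipschitz function on an open set $\mathcal U$. We call this graph the *front*.

The first two theorems hold under Assumptions 1 and 2 of Section 2. These allow any continuous datum of either sign plus finitely many downward steps across continuous curves.

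**Theorem 1.** *On each compact subset of the domain $\{S<0\}$ we have $u=O(e^{-\sigma/\varepsilon})$ for some $\sigma>0$.*

**Theorem 2.** *Let $F$ be differentiable at $(y_0,t_0)\in\mathcal U$, with derivatives $F_y,F_t$ there, and let $x_0=F(y_0,t_0)$. Then $F_t>3F_y^2$. Put*
$$\kappa=\tfrac12\sqrt{F_t-3F_y^2}.$$
*There are numbers $x_k=x_k(\varepsilon)$, $k\ge1$, with*
$$x_k\to x_0,\qquad (x_k-x_{k+1})/\varepsilon\to+\infty,$$
*such that for every $n\ge1$ and $R>0$*
$$u(x,y,t)=\sum_{k=1}^n\frac{2\kappa^2}{\cosh^2\big(\frac\kappa\varepsilon\,[x-x_k-F_y(y-y_0)-F_t(t-t_0)]\big)}+o(1),\tag{6}$$
*uniformly for $x_n-R\varepsilon\le x\le x_0+R$ and $|y-y_0|+|t-t_0|\le R\varepsilon$.*

By Rademacher's theorem, (6) holds at almost every point of the front. For a wedge the front can be computed.

**Theorem 3.** *Let $V=c^2\mathbf 1\{x\le2a|y|\}$, $c>0$.*

1. *If $a\ge0$ (compression), then for all $y$ and $t>0$*
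$$F(y,t)=\max\big\{4(c+a)^2t,\ \ 2a|y|+(4c^2+12a^2)t\big\}.\tag{7}$$
2. *If $a<0$ (expansion), then $F$ is differentiable at $(0,t)$, $F_y(0,t)=0$, and $F(0,t)=4\big(\sqrt{c^2+a^2}-|a|\big)^2t$.*

**Corollary 1.** *Let $u$ solve (1) with $\varepsilon=1$ and a bounded measurable datum. Suppose that outside some disc the datum equals $c^2$ for $x<2a|y|-R_0$, vanishes for $x>2a|y|+R_0$, and lies in $[0,c^2]$ in between. Let*
$$\kappa=\begin{cases}c+a,&0\le a<c,\ \ |\xi|<4(c-a)\quad\text{(Mach stem)},\\ c,&a\ge0,\ \ |\xi|>4\max(c-a,0)\quad\text{(incident bore)},\\ \sqrt{c^2+a^2}-|a|,&a<0,\ \ \xi=0.\end{cases}$$
*Then there are $x_k(t)=F(\xi,1)t+o(t)$ with $x_k-x_{k+1}\to+\infty$ such that, as $t\to\infty$,*
$$u(x,\xi t,t)=\sum_{k=1}^n\frac{2\kappa^2}{\cosh^2\kappa(x-x_k(t))}+o(1)$$
*uniformly for $x_n(t)-R\le x\le(F(\xi,1)+R)t$, for all $n$ and $R$.*

**Remark 1.1.** For $a>0$ this proves the predictions of [4] for the critical slope $a=c$, the length of the stem, and its amplitude $2(c+a)^2$. As $a\uparrow c$ the amplitude tends to eight times the jump. It is the counterpart for bores of Miles' resonance of solitary waves [16].

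For $a<0$, the amplitude $2(c-|a|)^2$ is proposed in [4] when $|a|<c$, and decay in time when $|a|>c$. By Corollary 1 this is correct only to first order in $a$. There is no critical slope for the leading solitons on the axis.

**Remark 1.2.** For a step $V=c^2\mathbf 1\{x\le f(y)\}$ with $f\in C^2$, the set $\mathcal U$ is the whole half-plane $t>0$. Indeed, when $P_\omega$ almost touches $\mathcal S$, a path can stay in $\mathcal S$ on a short interval of length $\ell$ at a cost $I=O(\ell^3)$, so that $S>0$.

**Remark 1.3.** The number $n$ in (6) is arbitrary but fixed. We do not obtain the rate at which the gaps grow, and we do not treat the corners of the front or the interior of the oscillatory zone.

We know of no Riemann–Hilbert formulation for data of this generality. Instead, we split the tau function of [18] according to the number $n$ of Airy lines that are drawn into $\mathcal S$. This number plays the role of the degree of the Laguerre polynomial in [3]. A correlation inequality reduces the large deviation estimates to a single line (Section 3). A matrix integral shows that the $n$-th term is locally the $n$-th power of a fixed exponential, and equation (1) then forces all but two consecutive terms to be negligible (Section 4). The wedge is treated in Section 5.

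## 2. Preliminaries

Throughout, $C$ and $\sigma$ are positive constants independent of $\varepsilon$, and $O(\varepsilon^\infty)$ means $O(\varepsilon^m)$ for every $m$.

**Assumption 1.** $V=V_0+\sum_{j=1}^mc_j\mathbf 1\{x\le f_j(y)\}$, where $m\ge0$, the real functions $V_0,f_j$ are continuous, and $c_j>0$. Moreover $V\not\equiv0$, $|V|\le C_0$, and $V=0$ for $x>C_0(1+|y|)$.

The actual datum may be $V$ itself or a microscopic modification of it.

**Assumption 2.** The datum $V^\varepsilon$ is measurable, $|V^\varepsilon|\le C_0$, and $V^\varepsilon=0$ for $x>C_0(1+|y|)$. For some $\delta_\varepsilon\to0$, its support lies within $\delta_\varepsilon$ of $\mathcal S$. For $|y|>\delta_\varepsilon$, the value $V^\varepsilon(x,y)$ lies between the infimum and the supremum of $V$ on the $\delta_\varepsilon$-disc about $(x,y)$.

Define $V_*$ like $V$, but with strict inequalities $x<f_j(y)$. If $z_\varepsilon\to z=(X,Y)$ and $Y\ne0$, then
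$$V_*(z)\le\liminf V^\varepsilon(z_\varepsilon)\le\limsup V^\varepsilon(z_\varepsilon)\le V(z).\tag{8}$$

### 2.1. The solution formula

Let $\mathcal A_1>\mathcal A_2>\cdots$ be the stationary Airy line ensemble. With $\alpha=(12t)^{1/3}$, define the *lines*
$$X_i^\omega(Y)=P_\omega(Y)-\alpha\varepsilon^{2/3}\mathcal A_i\Big(\frac{Y-y}{\alpha^2\varepsilon^{1/3}}\Big),\qquad X_1^\omega<X_2^\omega<\cdots.\tag{9}$$
By [7] they are a limit of non-intersecting Brownian bridges and have the *Brownian Gibbs property*. That is, given everything else, $X_1,\dots,X_n$ on an interval are Brownian bridges of variance $2\varepsilon$ per unit length, conditioned to avoid each other and $X_{n+1}$. Only finitely many lines meet a compact set, and $\mathbb E|\mathcal A_i(0)|<\infty$.

The lines attached to $\tilde\omega=(\tilde x,\tilde y,\tilde t)$ are the images of those attached to $\omega$ under
$$\Phi(X,Y)=\big(\tilde x+\lambda(X-x),\ \tilde y+\lambda^2(Y-y)\big),\qquad\lambda=(\tilde t/t)^{1/3}.\tag{10}$$
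Put
$$H=\frac1\varepsilon\sum_{i\ge1}\int V^\varepsilon(X_i^\omega(Y),Y)\,dY,\qquad\tau(\omega)=\mathbb E\,e^H,\qquad u=2\varepsilon^2\partial_x^2\log\tau.\tag{11}$$

**Proposition 1** ([18, Theorems 1.3 and 5.1], rescaled). *If $V^\varepsilon\in C_c^\infty$, then (11) is the global $L^2$ solution [5] of (1) with this datum. Moreover $\tau=\det(1+\mathcal K)$ on $L^2(0,\infty)$, with the kernel (25) below.*

**Lemma 2.1.** *Under Assumption 2, $\tau$ is finite and extends holomorphically to $|\operatorname{Im}x|<1$. There $|\tau|\le\exp(C\varepsilon^{-3})$, locally uniformly in $(\operatorname{Re}x,y,t)$. If data in $C_c^\infty$, obeying the bounds of Assumption 2 with a common constant in place of $C_0$, converge a.e. to $V^\varepsilon$, then the corresponding solutions converge to (11) pointwise and locally boundedly.*

The proof is in Appendix A. We take this limit as *the* solution for non-decaying data. It satisfies (1) in the sense of distributions. For the data covered by [18, Theorem 1.4], it is the classical solution constructed there.

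**Lemma 2.2.** *Let $g$ be holomorphic in $|s|<3r$, with $|g|\le\exp(C\varepsilon^{-3})$ there and $|g|\le\delta$ on $[-r,r]$. Then $|g^{(k)}|\le C_k\varepsilon^{-6k}(\delta+e^{-1/\varepsilon})$ on $[-r,r]$.*

*Proof.* A Taylor polynomial of degree $O(\varepsilon^{-3})$ approximates $g$ within $e^{-1/\varepsilon}$ in $|s|\le2r$. Apply Markov's inequality to the polynomial and Cauchy's estimate to the remainder. ∎

### 2.2. The least action problem

Put $\beta(Y)=1+Y^2$ and $\|f\|=\sup|f|/\beta$. For $\omega$ in a compact subset of $\Omega$ there is $d_0>0$ such that
$$\mathcal S\subset\{X\le P_\omega(Y)-5d_0\beta(Y)\}.\tag{12}$$
We shall use the soliton phase
$$\theta_{p,q}(x,y,t)=-(p+q)x+(q^2-p^2)y+4(p^3+q^3)t.\tag{13}$$

Consider a path that leaves the parabola at $Y_-=y-12tp$ along the tangent, of slope $-2p$, and follows it to a point $(X_a,Y_a)$. Suppose that from a point $(X_b,Y_b)$ it returns along the tangent at $Y_+=y+12tq$, of slope $2q$. If $V=0$ a.e. on these two segments, the identity $I(h)=\frac14\int(\gamma'^2-P_\omega'^2)\,dY$ gives
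$$J_\omega=\theta_{p,q}(\omega)+(pX_a+p^2Y_a)+(qX_b-q^2Y_b)+\int_{Y_a}^{Y_b}\Big(V-\frac{\gamma'^2}4\Big)dY.\tag{14}$$
With the middle piece fixed, the right side is a cubic in $p$ plus a cubic in $q$. Tangency means that $p$ and $q$ are the larger critical points of these cubics, that is, their local minima.

An *excursion* of a path is obtained by keeping $h$ on one component of $\{h>0\}$ and setting $h=0$ elsewhere.

**Lemma 2.3.**

(a) *The maximum (5) is attained, and the maximizers form a $\|\cdot\|$-compact set. Up to its first visit to $\mathcal S$, a maximizer follows the parabola and then a tangent. The symmetric statement holds after its last visit.*

(b) *$S$ is locally Lipschitz. Locally $S(x-\delta,y,t)\ge S(x,y,t)+\sigma\delta$ for small $\delta>0$, and $S\to-\infty$ as $x\to+\infty$.*

(c) *Let $S(\omega_0)=0$. Then every excursion of a maximizer is a maximizer. If it has parameters $p,q$, then $F$ is touched from below at $(y_0,t_0)$ by a smooth function with gradient $\big(q-p,\ (p+q)^2+3(q-p)^2\big)$. In particular, if $F$ is differentiable there, every maximizer is a single excursion, and*
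$$q-p=F_y,\qquad p+q=2\kappa>0.\tag{15}$$

*Proof.* (a) By (12), a path is in $\mathcal S$ only where $h\ge5d_0\beta$. Hence for every $L$
$$\int V(\gamma,Y)\,dY\le C_0\Big(2L+\frac1{5d_0L^2}\int h\,dY\Big),$$
and so $J\le C-I/2$. The sets $\{I\le K\}$ are uniformly bounded and equicontinuous, hence $\|\cdot\|$-compact. On them, visits to $\mathcal S$ are confined to a bounded interval. So meeting $\mathcal S$ is a closed condition, and $J$ is upper semicontinuous because $V$ is. This gives existence and compactness.

Off $\mathcal S$, small variations give $h''=1/(6t)$ where $h>0$, and $h'=0$ where $h=0$. Thus $h=\max(Y-Y_-,0)^2/(12t)$ before the first visit, which is the assertion.

(b) Let $h$ be a maximizer for $\omega$. By (a) it is supported in a fixed compact interval; let $\chi$ be a cutoff equal to 1 there. For $\tilde\omega$ near $\omega$, use the competitor $\max\big(h+\chi(P_{\tilde\omega}-P_\omega),0\big)$. The part of the path in $\mathcal S$ is unchanged, and $I$ increases by at most $C|\tilde\omega-\omega|$.

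If $\tilde\omega=(x-\delta,y,t)$, use $\max(h-\delta,0)$ instead. Then $I$ decreases by at least $\delta\,|\{h>\delta\}|/(12t)\ge\sigma\delta$. Finally, $d_0$ can be kept fixed as $x\to\infty$, while $\max h\to\infty$. So $I\to\infty$ and $S\to-\infty$.

(c) $J$ is the sum of the contributions of the excursions. One that meets $\mathcal S$ contributes at most $0$, and one that does not contributes a negative amount. As the sum is zero, all of them are maximizers.

Take one excursion, and choose $Y_a,Y_b$ inside it, close to $Y_-,Y_+$. For $\omega$ near $\omega_0$, keep the middle piece and redraw the two tangents. Then (14) is a smooth function of $\omega$ that does not exceed $S$ and vanishes at $\omega_0$. Since $p,q$ are critical points, its differential there is $\theta_{p,q}$. As $p+q=(Y_+-Y_-)/(12t_0)>0$, its zero set is the graph of the required function.

If $F$ is differentiable, then $p,q$, and hence $Y_\pm$, are determined by (15). So there is only one excursion. ∎

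### 2.3. Large deviations of one line

**Proposition 2** ([8], and [9, Theorem 1.1] for the rate). *For fixed $\omega$ and $L$, the function $P_\omega-X_1^\omega$ satisfies a large deviation principle in $C[-L,L]$ with speed $\varepsilon^{-1}$. The rate function is good and equals $k\mapsto\inf\{I(h):h\ge0,\ h=k\text{ on }[-L,L]\}$.*

**Lemma 2.4.** *Let $\omega_\varepsilon\to\omega_0\in\Omega$ and $X_1=X_1^{\omega_\varepsilon}$, and let $H_1$ be the first term of $H$. For every $\delta>0$ we have $\mathbb P(\|X_1-P_{\omega_0}\|>\delta)\le e^{-\sigma/\varepsilon}$. For every Borel set $B$ of continuous functions,*
$$\limsup_{\varepsilon\to0}\varepsilon\log\mathbb E[e^{H_1};X_1\in B]\le\max\{J_{\omega_0}(\gamma):\gamma\text{ is a path in the }\|\cdot\|\text{-closure of }B\}.$$

*Proof.* Proposition 2 and stationarity give $\mathbb P(\sup_{[j,j+1]}|\mathcal A_1|>r)\le e^{-\sigma r^{3/2}}$ for large $r$. Summing over $j$, we get for all large $L$
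$$\mathbb P\Big(\sup_{|Y|\ge L}|X_1-P_{\omega_\varepsilon}|/\beta>\delta\Big)\le e^{-\sigma_\delta L^3/\varepsilon}.\tag{16}$$
Combine this with Proposition 2 and (10). The probability that $X_1$ is at distance more than $\delta$ from the compact set $\{P_{\omega_0}-h:I(h)\le K\}$ is then at most $e^{-(K-o(1))/\varepsilon}$. Small $K$ gives the first claim.

If $X_1$ avoids $\operatorname{supp}V^\varepsilon$ for $|Y|\ge L$, then $H_1\le2C_0L/\varepsilon$. So (16) gives $\mathbb Ee^{2H_1}\le e^{C/\varepsilon}$. Finally, if functions $X^\varepsilon$ converge in $\|\cdot\|$ to a path $\gamma$, then (8) and Fatou's lemma give
$$\limsup\int V^\varepsilon(X^\varepsilon,Y)\,dY\le\int V(\gamma,Y)\,dY.$$
These are the hypotheses of the upper bound in Varadhan's lemma. The maximum is attained as in Lemma 2.3(a). ∎

## 3. Asymptotics in the domain $S<0$

### 3.1. Exchange of lines

For two sequences $X,X'\in C(\mathbb R)^{\mathbb N}$ and an integer $k\ge0$, put
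$$X^\wedge_i=\min(X_{i+k},X_i'),\qquad X^\vee_i=\max(X_i,X'_{i-k}),$$
where $X_j'=-\infty$ for $j\le0$. The next lemma is a version of Sheffield's swapping argument for height functions [20]. See [10] for related inequalities for line ensembles.

**Lemma 3.1.** *Let $f_1,\dots,f_4\ge0$ be Borel functions with $f_1(X)f_2(X')\le f_3(X^\wedge)f_4(X^\vee)$ for all $X,X'$. Then $\mathbb Ef_1\,\mathbb Ef_2\le\mathbb Ef_3\,\mathbb Ef_4$ for the lines (9).*

*Proof.* First take the uniform law on $m$ non-intersecting simple random walk bridges, the $i$-th going from $2i$ to $2i$. Extend them as constants outside their interval, and set the remaining lines equal to a large constant. Encode $X$ and $X'$ by the $(m+k)$-tuples
$$(X_1,\dots,X_m,+\infty,\dots,+\infty),\qquad(-\infty,\dots,-\infty,X_1',\dots,X_m').$$
Their minimum and maximum encode $X^\wedge$ and $X^\vee$. These are again non-intersecting bridges with the same end points. So the claim is the four functions theorem of Ahlswede and Daykin [1].

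The law of (9) is obtained from such laws by rescalings and successive weak limits. It remains to show that the property survives a weak limit.

By Lusin's theorem we may assume $f_1,f_2$ bounded, upper semicontinuous and compactly supported. By the Vitali–Carathéodory theorem we may assume $f_3,f_4$ lower semicontinuous. Adding a small constant to $f_3,f_4$ makes the hypothesis strict. Now approximate $f_1,f_2$ from above and $f_3,f_4$ from below by their bounded Lipschitz envelopes. For a large Lipschitz constant the hypothesis still holds. Otherwise the violating pairs would have a convergent subsequence, whose limit would contradict the strict inequality. For bounded continuous functions the conclusion passes to the limit. ∎

At each $Y$, the values of $X^\wedge,X^\vee$ are a rearrangement of those of $X,X'$. Hence
$$H(X^\wedge)+H(X^\vee)=H(X)+H(X').$$
In the applications, the $f_j$ are set to zero off the set of ordered sequences for which $H$ converges absolutely. This set has full measure and is preserved by the exchange.

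### 3.2. Proof of Theorem 1

Let $\omega_\varepsilon\to\omega_0\in\Omega$ and $P=P_{\omega_0}$. Take $d_0$ from (12) and $0<d<d_0$, and put
$$P_j=P-jd\beta,\qquad Q_j=P-jd_0\beta.$$
For small $\varepsilon$, the support of $V^\varepsilon$ lies strictly to the left of $Q_4$.

The *trace* of a line $X_i$ is $\min(X_i,P_1)$. It is *trivial* if it equals $P_1$. The lines with non-trivial trace are $X_1,\dots,X_M$, where $M<\infty$ almost surely, and $H$ depends only on their traces. For a set $E$ of finite tuples of non-trivial traces, put
$$\nu(E)=\mathbb E\big[e^H;\ \text{the tuple of traces of }X_1,\dots,X_M\text{ lies in }E\big].$$
The total mass of $\nu$ is $\tau$. The empty tuple has mass $\nu_0=\mathbb P(M=0)=1+O(e^{-\sigma/\varepsilon})$, by Lemma 2.4.

If $X'$ has only trivial traces, then $X^\vee$ carries the first $k$ traces of $X$, and $X^\wedge$ carries the others. So for any set $E$ of $k$-tuples and any set $E'$ of tuples, Lemma 3.1 gives
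$$\nu_0\,\nu(E\times E')\le\nu(E)\,\nu(E').\tag{17}$$

Now let $S(\omega_0)<0$, and let $B$ be the set of all non-trivial traces. A path in the closure of the corresponding set of lines touches $P_1$. Either it meets $\mathcal S$, and $J\le S(\omega_0)$, or it does not, and $J=-I\le-\sigma$. Lemma 2.4 gives $\nu(B)\le e^{-\sigma/\varepsilon}$.

By (17), $\tau-\nu_0\le\nu(B)\tau/\nu_0$. Thus $\tau=1+O(e^{-\sigma/\varepsilon})$. This holds along every sequence $\omega_\varepsilon\to\omega_0$ with the same $\sigma$, so it holds uniformly near $\omega_0$ after decreasing $\sigma$. Lemmas 2.1 and 2.2, applied to $s\mapsto\tau(x+\varepsilon s,y,t)-1$, give the same bound for $u$. ∎

## 4. Domain of asymptotic solitons

In this section $\omega_0=(x_0,y_0,t_0)$ is as in Theorem 2, $p,q$ are given by (15), and $\theta=\theta_{p,q}$. The notation of Section 3.2 remains in force, and $\omega_\varepsilon$ is an arbitrary sequence tending to $\omega_0$.

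### 4.1. Counting the lines

By Lemma 2.3, all maximizers have $\{h>0\}=(Y_-,Y_+)$. Choose
$$Y_-<Y_0<Y_1<Y_2<Y_3<Y_4<Y_5<Y_+,$$
with $Y_2$ and $Y_3$ so close to $Y_-$ and $Y_+$ that the two tangent segments have $h<d_0$ on $[Y_-,Y_2]\cup[Y_3,Y_+]$. Outside $(Y_2,Y_3)$ all maximizers then coincide; call this common part $\gamma$. By compactness we can choose $d$ so small that every maximizer satisfies $X\le P_6$ on $[Y_0,Y_5]$.

Fix $0<\eta\le d/4$. Call a line $X$ *regular* if
$$|X-\gamma|<\eta\ \text{ on }[Y_0,Y_2]\cup[Y_3,Y_5],\qquad X<P_5\ \text{ on }[Y_0,Y_5],\qquad X>Q_2\ \text{ outside }[Y_2,Y_3].$$
Regularity depends only on the trace. Every line close enough to a maximizer is regular, and so is every line between two regular ones.

Call a configuration *good* if $M=0$, or if $X_1$ and $X_M$ are regular. Otherwise call it *bad*. Put
$$N=\#\{i:X_i(Y_2)\le P_4(Y_2)\},\qquad\tau_n=\mathbb E[e^H;N=n],\qquad\tau_n^{\rm bad}=\mathbb E[e^H;N=n,\text{ bad}],$$
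and $\tau_{-1}=0$. Then $\tau=\sum_n\tau_n$, and $N=M$ on good configurations.

**Lemma 4.1.** *At the points $\omega_\varepsilon$ we have*
$$\tau_n\tau_m\le\tau_{n-1}\tau_{m+1}\qquad(n>m\ge0),\tag{18}$$
$$\tau_n^{\rm bad}\le e^{-\sigma/\varepsilon}(\tau_n+\tau_{n-1})\qquad\text{uniformly in }n\ge0,\tag{19}$$
$$\tau_0=1+O(e^{-\sigma/\varepsilon}),\qquad\varepsilon\log\tau_n\to0\quad\text{for each fixed }n.\tag{20}$$

*Proof.* Take $k=1$ in Lemma 3.1. If $N(X)=n>m=N(X')$, then $N(X^\wedge)=n-1$ and $N(X^\vee)=m+1$. This gives (18).

Let $B$ be the set of non-trivial irregular traces. A path that touches $P_1$ and has $J\ge0$ must meet $\mathcal S$, so it is a maximizer. It is therefore not a limit of irregular lines. Lemma 2.4 gives $\nu(B)\le e^{-\sigma/\varepsilon}$.

In a bad configuration the first or the last trace lies in $B$. Removing that trace lowers $N$ by 0 or 1. So (17), with $k=1$ or summed over $k=M-1$, gives $\tau_n^{\rm bad}\le2\nu_0^{-1}\nu(B)(\tau_n+\tau_{n-1})$. This is (19).

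Since $\tau_0=\nu_0+\tau_0^{\rm bad}$, the first part of (20) follows. The good part of $\tau_1$ is at most $\mathbb Ee^{H_1}\le e^{o(1)/\varepsilon}$, by Lemma 2.4. Hence $\limsup\varepsilon\log\tau_1\le0$. By (18) with $m=0$, the same holds for every $\tau_n$.

For the lower bound, take a maximizer $h$ and $\delta>0$. Raising $h$ slightly and mollifying, we obtain $0\le\hat h\in C_c^\infty$ with $\hat h>h$ on $\operatorname{supp}h$ and
$$\int V_*(P-\hat h,Y)\,dY-I(\hat h)\ge-\delta.$$
Shifting $X_1,\dots,X_n$ by $-\hat h$ preserves the order of the lines. The Gibbs property and the Cameron–Martin formula therefore give, for every $f\ge0$,
$$\mathbb Ef(X)\ge\mathbb E\Big[f(X_1-\hat h,\dots,X_n-\hat h,X_{n+1},\dots)\exp\Big(-\frac1{4\varepsilon}\sum_{i\le n}\int(\hat h'^2+2\hat h''X_i)\,dY\Big)\Big].$$
Take $f=e^H\mathbf 1\{N=n\}$. By (9), $X_i\to P$ in probability, both in $L^1_{\rm loc}$ and at $Y_2$. Also $\mathbb P(M=0)\to1$. So with probability tending to one the shifted configuration has $N=n$, and the exponent above equals $-(nI(\hat h)+o(1))/\varepsilon$. By (8), it also has
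$$\varepsilon H\ge n\int V_*(P-\hat h,Y)\,dY-o(1).$$
Thus $\liminf\varepsilon\log\tau_n\ge-n\delta$. ∎

### 4.2. Dependence on the point of observation

Let $n_\varepsilon=\lfloor\log^2\varepsilon\rfloor$. For $w\in\mathbb C^3$ write $|w|=\max|w_j|$.

**Lemma 4.2.** *Fix $R>0$. There are functions $T_n(w)$, $0\le n\le n_\varepsilon$, holomorphic in $|w|<R$, with the following properties, uniformly in $n$ and $w$. For real $w$,*
$$\tau_n(\omega_\varepsilon+\varepsilon w)=(1+O(\varepsilon^\infty))\,T_n(w)+r_n,\qquad0\le r_n\le\tau_n^{\rm bad}(\omega_\varepsilon+\varepsilon w).\tag{21}$$
*Moreover, for positive measures $\rho_n$ independent of $w$,*
$$T_n(w)=\int\exp\big(n\theta(w)+n\,e(w,\cdot)\big)\,d\rho_n,\qquad|e|\le C\eta|w|+o(1),\quad e(0,\cdot)=0,\tag{22}$$
*where $C$ does not depend on $\eta$.*

*Proof.* Take $T_0=1$, and let $n\ge1$. Write $X=X^{\omega_\varepsilon}$ and $\tilde X=X^{\omega_\varepsilon+\varepsilon w}=\Phi(X)$. Let $\tilde Y_1,\tilde Y_4$ be the images of $Y_1,Y_4$ under $\Phi$. The map $\Phi$ moves the curves $P_j,Q_j$ by $O(\varepsilon)$ in the norm $\|\cdot\|$. Let $G$ be the event on which the following hold for all $i\le n$:

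1. $X_{n+1}>P_2$ everywhere, $X_1>Q_3$ outside $(Y_1,Y_4)$, and $|X_i-\gamma|\le2\eta$ at $Y_1$ and $Y_4$.
2. $\tilde X_i<P_4$ on $[Y_2,Y_3]$, and $|\tilde X_i-\gamma|\le\eta$ at $Y_2$ and $Y_3$.
3. $Q_3<\tilde X_i<P_4$ on the two windows $[\tilde Y_1,Y_2]$ and $[Y_3,\tilde Y_4]$.

If $\tilde X$ is good and $N(\tilde X)=n$, then $G$ occurs. Conversely, on $G$ we have $\tilde X_{n+1}>P_3$ and $N(\tilde X)=n$. So $\tau_n=\mathbb E[e^{H(\tilde X)};G]+r_n$, with $r_n$ as in (21). On $G$, the value $H(\tilde X)$ depends only on $\tilde X_1,\dots,\tilde X_n$ restricted to $[Y_2,Y_3]$.

Condition on the lines with $i>n$, and on the first $n$ lines of $X$ outside $(Y_1,Y_4)$. This decides condition 1. Let $Z$ be the Gibbs normalization for $X$, including the $n$ heat kernels between the end points. By Brownian scaling, the normalization for $\tilde X$ is $\lambda^{-n}Z$. Under conditions 1–3 the lines avoid $\tilde X_{n+1}$ automatically. Hence
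$$\mathbb E[e^{H(\tilde X)};G]=\mathbb E\Big[\mathbf 1_{\{\text{cond. }1\}}\frac{\lambda^n}{Z}\iint k^\circ(\tilde{\mathbf x}^1,\mathbf x^2)\,\Gamma(\mathbf x^2,\mathbf x^3)\,k^\circ(\mathbf x^3,\tilde{\mathbf x}^4)\,d\mathbf x^2d\mathbf x^3\Big].$$
Here $\mathbf x^1,\mathbf x^4$ are the positions of $X_1,\dots,X_n$ at $Y_1,Y_4$, and $\tilde{\mathbf x}^1,\tilde{\mathbf x}^4$ are their images under $\Phi$. The factor $\Gamma\ge0$ is the weight of the middle interval; it contains $e^H$ and condition 2, and it does not depend on $w$. Finally, $k^\circ$ is the transition density of $n$ non-intersecting Brownian motions across a window, subject to condition 3.

Without condition 3, this density for a window of length $L$ is given by the Karlin–McGregor and Harish-Chandra–Itzykson–Zuber formulas (see [13]):
$$k(\mathbf x,\mathbf x')=\frac{C_n\Delta(\mathbf x)\Delta(\mathbf x')}{(\varepsilon L)^{n^2/2}}\int_{U(n)}\exp\Big(-\frac{\operatorname{tr}(W\Xi'W^*-\Xi)^2}{4\varepsilon L}\Big)dW.\tag{23}$$
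Here $\Delta$ is the Vandermonde determinant, $\Xi=\operatorname{diag}\mathbf x$ and $\Xi'=\operatorname{diag}\mathbf x'$.

The corresponding bridges are the eigenvalues of a Hermitian Brownian bridge from $\Xi$ to $W\Xi'W^*$, with $W$ random. On a window $\gamma$ is affine, and both end matrices are within $3\eta$ of $\gamma$ times the identity. The centred matrix bridge has norm exceeding $\eta$ with probability at most $Cn^2e^{-\sigma/(\varepsilon n^2)}=O(\varepsilon^\infty)$. Off this event the eigenvalues stay within $4\eta\le d$ of $\gamma$, so condition 3 holds. Thus $k^\circ=(1+O(\varepsilon^\infty))k$.

Define $T_n(w)$ by replacing $k^\circ$ with $k$. This gives (21), and (23) shows that $T_n$ is holomorphic. Let $\rho_n$ be the integrand at $w=0$, regarded as a measure in all the variables, including the two unitary matrices.

As $w$ varies, $\lambda^n$ and the prefactors in (23) change by a factor $\exp O(\varepsilon n^2)$. The exponent for the first window is $-\psi/\varepsilon$, where
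$$\psi=\frac{\operatorname{tr}(W\Xi_2W^*-\tilde\Xi_1)^2}{4(Y_2-\tilde Y_1)}.$$
As a function of $\tilde\omega=\omega_\varepsilon+\varepsilon w$, it has second derivatives $O(n)$. At $\tilde\omega=\omega_\varepsilon=(x,y,t)$, put $\Sigma=(W\Xi_2W^*-\Xi_1)/(Y_2-Y_1)$. By (10),
$$-d\psi=\frac12\operatorname{tr}\Big[\Sigma\Big(dx+\frac{\Xi_1-x}{3t}\,dt\Big)\Big]-\frac14\operatorname{tr}\Sigma^2\,\Big(dy+\frac{2(Y_1-y)}{3t}\,dt\Big).$$
In operator norm, $\Sigma=-2p+O(\eta)$ and $\Xi_1-x=-2p(Y_1-y)-12tp^2+O(\eta)$. Therefore
$$-d\psi=n\,(-p\,dx-p^2dy+4p^3dt)+O(n\eta).$$
In the same way the second window gives $n(-q\,dx+q^2dy+4q^3dt)+O(n\eta)$. The sum is $n\theta+O(n\eta)$, which proves (22). ∎

For fixed $n$, (19) and (20) give $r_n=o(\tau_n)$. The functions $\tau_n$ do not depend on $\eta$. Letting $\eta\to0$ in (22), we obtain
$$\frac{\tau_n(\omega_\varepsilon+\varepsilon w)}{\tau_n(\omega_\varepsilon)}\to e^{n\theta(w)}\qquad\text{locally uniformly in }w\in\mathbb R^3.\tag{24}$$

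### 4.3. Only two terms survive

**Lemma 4.3.** *Suppose that $\limsup\tau_{m+1}(\omega_\varepsilon)/\tau_m(\omega_\varepsilon)<1/4$ for some fixed $m$. Pass to a subsequence along which the limits $\pi_n=\lim\tau_n(\omega_\varepsilon)/\tau(\omega_\varepsilon)$ exist. Then $\pi$ is a probability distribution carried by at most two consecutive integers, and $u(\omega_\varepsilon)\to8\kappa^2\operatorname{Var}\pi$.*

*Proof.* By (18), $\tau_n/\tau\le4^{m-n}$ at $\omega_\varepsilon$ for $n\ge m$. So $\sum\pi_n=1$.

Let $r>0$ be small. For real $|w|\le r$, (24) gives $\tau_{m+1}/\tau_m<1/2$ at $\omega_\varepsilon+\varepsilon w$. By (18), the terms with $n>n_\varepsilon$ contribute $O(\varepsilon^\infty)\tau$ there. By (19), so do the remainders $r_n$. Therefore
$$\frac{\tau(\omega_\varepsilon+\varepsilon w)}{\tau(\omega_\varepsilon)}=(1+O(\varepsilon^\infty))\,T(w),\qquad T(w)=\sum_{n\le n_\varepsilon}\frac{T_n(w)}{\tau(\omega_\varepsilon)}.$$
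By (21) and (22), $|T_n(w)|\le2\tau_n(\omega_\varepsilon)\,e^{n(C|w|+o(1))}$. So $T$ is uniformly bounded for complex $|w|<3r$, if $r$ is small. At real points it converges to $\sum\pi_ne^{n\theta(w)}$, by (24). By Vitali's theorem it converges with all derivatives.

Apply Lemmas 2.1 and 2.2, in the variable $w_1$, to the difference $\tau(\omega_\varepsilon+\varepsilon w)/\tau(\omega_\varepsilon)-T(w)$; note that $\tau(\omega_\varepsilon)\ge1/2$. Its $w_1$-derivatives are $O(\varepsilon^\infty)$. Consequently, uniformly for real $|w|\le r$,
$$u(\omega_\varepsilon+\varepsilon w)\to8\kappa^2\Psi''(\theta(w)),\qquad\Psi(s)=\log\sum_n\pi_ne^{ns}.$$

The limit solves (1) with $\varepsilon=1$. The phase (13) satisfies $\theta_x\theta_t+3\theta_y^2=-\theta_x^4$, so the equation becomes
$$\big(\Psi''''+6\Psi''^2-\Psi''\big)''=0.$$
This holds near $s=0$, hence for all $s\le0$ by analyticity. The bracket tends to zero as $s\to-\infty$, so it vanishes identically. The derivatives of $\Psi$ at $s=0$ are the cumulants of $\pi$, and the vanishing of the bracket there reads
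$$\sum_{i,j}\pi_i\pi_j\,(i-j)^2\big((i-j)^2-1\big)=0.$$
Every term is non-negative. Thus $\pi_i\pi_j=0$ whenever $|i-j|\ge2$. ∎

### 4.4. Proof of Theorem 2

The inequality $F_t>3F_y^2$ is contained in (15). Put $\ell_k=\log(\tau_k/\tau_{k-1})$. By (18), $\ell_1\ge\ell_2\ge\cdots$. By (24),
$$\ell_k(\omega_\varepsilon+\varepsilon w)-\ell_k(\omega_\varepsilon)\to\theta(w)$$
locally uniformly, for *every* sequence $\omega_\varepsilon\to\omega_0$. Hence there is $\delta_k>0$ such that, on the line $y=y_0$, $t=t_0$ and for small $\varepsilon$,
$$|\ell_k(x+\varepsilon s)-\ell_k(x)+2\kappa s|\le\kappa\qquad(|x-x_0|\le\delta_k,\ |s|\le1).$$
Also $\ell_k(x_0)=o(1/\varepsilon)$ by (20). So the point
$$x_k=\sup\{x\in[x_0-\delta_k,x_0+\delta_k]:\ell_k(x)\ge0\}$$
satisfies $x_k\to x_0$, and then $\ell_k(x_k)\to0$ by (24).

Let $\omega_\varepsilon=(x,y,t)\to\omega_0$ with $|y-y_0|+|t-t_0|\le R\varepsilon$, and put
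$$s_k=-\frac{2\kappa}\varepsilon\big[x-x_k-F_y(y-y_0)-F_t(t-t_0)\big].$$
By the above and (15), if $s_k$ has a limit in $[-\infty,\infty]$, then $\ell_k(\omega_\varepsilon)$ has the same limit.

*Separation.* Take the point $(x,y_0,t_0)$ at which $s_k=-\log8$. There $\tau_k/\tau_{k-1}\to1/8$, so Lemma 4.3 applies. By (18), $\tau\le C\tau_{k-1}$, and so $\pi_{k-1}$ and $\pi_k$ are both positive. Hence $\pi_{k+1}=0$, that is, $\ell_{k+1}\to-\infty$. This means that $(x_k-x_{k+1})/\varepsilon\to+\infty$.

*Formula (6).* It suffices to check it along a subsequence of any sequence of points in the stated region. If $x$ tends to a limit greater than $x_0$, both sides tend to zero, by Theorem 1.

Otherwise $\omega_\varepsilon\to\omega_0$ and $s_{n+1}\to-\infty$, so Lemma 4.3 applies. We may assume that $s_1,\dots,s_n$ have limits in $[-\infty,\infty]$. At most one of these limits is finite. If none is, then $\pi$ is a point mass and both sides of (6) tend to zero. If $s_k\to s\in\mathbb R$, then $\pi$ is carried by $\{k-1,k\}$, with $\pi_k/\pi_{k-1}=e^s$. Then both sides tend to
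$$8\kappa^2\pi_{k-1}\pi_k=\frac{2\kappa^2}{\cosh^2(s/2)}.\qquad∎$$

## 5. The wedge

We prove Theorem 3. At a zero $\omega$ of $S$, take a maximizer consisting of one excursion. Let $(X_a,Y_a)$ and $(X_b,Y_b)$ be its first and last visits to $\mathcal S$.

We use the following observation. Suppose that the line through $(X_a,Y_a)$ with slope $-2p_0$ misses the parabola. Then $p_0$ lies between the two critical points of the cubic in (14). So replacing $p$ by any number $\ge p_0$ can only increase (14). The same holds for $q$, with slope $2q_0$.

### 5.1. Compression, $a\ge0$

Put $\varphi=\gamma-2a|Y|$, so that $\varphi(Y_a)=\varphi(Y_b)=0$. The integral in (14) equals $(c^2-a^2)(Y_b-Y_a)+E$, where
$$E=2a\varphi(0)\mathbf 1\{Y_a<0<Y_b\}-\int_{Y_a}^{Y_b}\Big(c^2\mathbf 1\{\varphi>0\}+\frac{\varphi'^2}4\Big)dY.$$

We claim that $E=0$. First, $\varphi\ge0$, since otherwise replacing $\varphi$ by $\max(\varphi,0)$ would increase $E$. Where $\varphi>0$ the path is straight. So $\{\varphi>0\}\cap(Y_a,Y_b)$ is either empty, in which case $E=0$, or a single interval $(Y',Y'')$ containing $0$.

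In the second case $Y_a<Y'$. Otherwise the path would touch the wall at an isolated corner, and cutting that corner would increase $J$. Likewise $Y''<Y_b$. The dilations $\varphi\mapsto s\varphi(\cdot/s)$ of the piece over $(Y',Y'')$ are therefore admissible for $s$ near 1. They multiply $E$ by $s$, so maximality gives $E=0$.

The lines $X=\pm2aY$ lie in $\mathcal S$ and so miss the parabola. We may therefore substitute
$$p=c-a\operatorname{sgn}Y_a,\qquad q=c+a\operatorname{sgn}Y_b$$
in (14), with $\operatorname{sgn}0=1$. All the terms containing $Y_a$ and $Y_b$ cancel, and we obtain
$$0=J\le\max\{\theta_{c-a,c+a},\ \theta_{c+a,c-a},\ \theta_{c+a,c+a}\}(\omega).$$
Now
$$\theta_{c\mp a,c\pm a}=-2c\,[x\mp2ay-(4c^2+12a^2)t],\qquad\theta_{c+a,c+a}=-2(c+a)[x-4(c+a)^2t].$$
So $x$ does not exceed the right side of (7).

Conversely, let $x$ equal the right side of (7), and by symmetry let $y\ge0$. Then $x>2ay+12a^2t$, so $\omega\in\Omega$.

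- If $y\ge4(c-a)t$, take $(p,q)=(c-a,c+a)$. The two tangents meet the wall $X=2aY$ at $Y=y+(12a\mp4c)t\ge0$.
- Otherwise take $p=q=c+a$. The tangents meet the two walls at $Y=(c+a)(y\mp4(c+a)t)/c$, on opposite sides of the corner.

In both cases join the two points along $X=2a|Y|$. Since $V\ge0$, (14) gives $J\ge\theta_{p,q}(\omega)=0$. So $S(\omega)\ge0$, and (7) follows from Lemma 2.3(b).

### 5.2. Expansion, $a<0$

Let $p=\sqrt{c^2+a^2}-|a|$, so that $p^2+2|a|p=c^2$. At a zero of $S$ with $x>0$, the vertical lines through the first and last visits miss the parabola. Substitute this $p$ for both parameters in (14), and bound the integral by $c^2(Y_b-Y_a)$. We get
$$0\le\theta_{p,p}(\omega)+p(X_a-2|a|Y_a)+p(X_b+2|a|Y_b)\le\theta_{p,p}(\omega),$$
because $X\le-2|a||Y|$ on $\mathcal S$. Thus $F\le4p^2t$ wherever $F$ is defined.

At $\omega=(4p^2t,0,t)$, the tangents with parameters $p,p$ meet the walls at $Y=\mp4p^2t/(p+|a|)$. Join these points by a vertical segment, which lies in $\mathcal S$. Then (14) gives $J=0$, so $F(0,t)=4p^2t$.

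At $(0,t)$ the function $F$ is touched from above by $4p^2t$, and from below by a smooth function, by Lemma 2.3(c). So it is differentiable there, with $F_y=0$. This proves Theorem 3. ∎

*Proof of Corollary 1.* The function $u(x/\varepsilon,y/\varepsilon,t/\varepsilon)$ solves (1), and its datum satisfies Assumption 2 with $\delta_\varepsilon=O(\varepsilon)$. Apply Theorems 2 and 3 at $(y_0,t_0)=(\xi,1)$, with $\varepsilon$ equal to the reciprocal of the original time. ∎

**Remark 5.1.** For $V=\mathbf 1\{x\le-y^2\}$ the argument of Section 5.2 gives
$$F(0,t)=\min_{p>0}\Big(4tp^2+\frac{(1-p^2)^2}{4p^2}\Big)=\frac{\sqrt{1+16t}-1}{2}.$$
After the change $t\mapsto12t$, this is the right edge of the oscillatory zone found in [19, Theorem 1.5] by a different method. Theorem 2 adds that this edge consists of solitons of amplitude $2(1+16t)^{-1/2}$.

## Appendix A. Growth of the tau function

Here we prove Lemma 2.1. First let $V^\varepsilon\in C_c^\infty$. For $z=(X,Y)$ put
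$$A_\pm(z,s)=\frac1{2\pi i\varepsilon}\int_{1+i\mathbb R}\exp\frac{4tp^3\pm p^2(Y-y)+p(X-s)}{\varepsilon}\,dp.$$
By Duhamel's formula, the kernel of [18, Theorem 1.3] is
$$\mathcal K(s,s')=\frac1\varepsilon\int A_+(z,x+s)V^\varepsilon(z)\Big[A_-(z,x+s')+\frac1\varepsilon\int\mathcal G(z,z')V^\varepsilon(z')A_-(z',x+s')\,dz'\Big]dz.\tag{25}$$
Here $\mathcal G\ge0$ is the Feynman–Kac kernel of $\varepsilon\partial_X^2+V^\varepsilon/\varepsilon$. It vanishes for $Y'\le Y$, and $\int\mathcal G\,dX'\le e^{C_0(Y'-Y)/\varepsilon}$.

Move the contour in $A_\pm$ to $\operatorname{Re}p=1+\max(\mp(Y-y),0)/(6t)$. On it the integrand is Gaussian in $\operatorname{Im}p$, because $12t\operatorname{Re}p\pm(Y-y)\ge12t$. For $X\le C_0(1+|Y|)$, $\operatorname{Re}s\ge-C$ and $|\operatorname{Im}s|\le3$, we obtain
$$|A_\pm(z,s)|\le\exp\frac{C(1+Y^2)-\sigma\max(\mp Y,0)^3-|X|-\operatorname{Re}s}{\varepsilon}.$$
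If $Y\le Y'$, then $\max(-Y,0)^3+\max(Y',0)^3\ge\max(|Y|,|Y'|)^3$. The integrals in (25) are therefore bounded in terms of $C_0$ alone:
$$|\mathcal K(s,s')|\le e^{(C-\operatorname{Re}s-s')/\varepsilon}\qquad(|\operatorname{Im}x|\le1,\ \operatorname{Re}s\ge-2,\ |\operatorname{Im}s|\le2,\ s'\ge0).$$

On each unit interval of $[0,m]$, replace $\mathcal K$ by its Taylor polynomial of degree $m$ in $s$ about the midpoint. For $s>m$ replace it by zero. The resulting operator has rank at most $m(m+1)$, and it approximates $\mathcal K$ within $e^{C/\varepsilon-m}$. So the $j$-th singular value of $\mathcal K$ is at most $e^{C/\varepsilon-\sigma\sqrt j}$. Hence $\det(1+\mathcal K)$ is holomorphic in $x$, and
$$\log|\tau|\le\sum_j\log\big(1+e^{C/\varepsilon-\sigma\sqrt j}\big)\le C\varepsilon^{-3}.$$

Now let $V^\varepsilon$ be general. Let $\Lambda$ be the total length of the $Y$-intervals spent by the lines in the region $X<C(1+|Y|)$. Apply the bound just proved to smooth data increasing to $C$ times the indicator of this region. Monotone convergence shows that $\mathbb Ee^{C\Lambda/\varepsilon}$ is locally bounded in $\omega$.

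The expected occupation measure of the lines is absolutely continuous. So for approximating data as in the lemma, the tau functions converge to $\tau$ at real points, by dominated convergence. By Jensen's inequality they are locally bounded below by a positive constant there. Vitali's theorem now gives the holomorphic extension, the bound, and the locally bounded convergence of the $x$-derivatives. ∎
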